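\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A sharp convexity criterion for translating solitons]{A sharp convexity criterion for translating solitons to the mean curvature flow in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

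\begin{abstract}
We prove that a complete immersed translating soliton in $\R^{n+1}$ with $H>0$ is convex if and only if the negative part of its least principal curvature is $o(H^{\theta_n})$ as $H\to0$. Here $\theta_n=0$ for $n\le7$, while for $n\ge8$ the exponent $\theta_n\in[\frac12,1)$ is determined by the Jacobi fields of quadratic minimal cones. For every $n\geq 8$ we construct examples showing that $o(H^{\theta_n})$ cannot be replaced by $\eps H^{\theta_n}$ for any $\eps>0$. This extends the convexity theorem of Xie and Yu for 2-convex translators.
\end{abstract}
\maketitle

\section{Introduction}

Solutions of the mean curvature flow that move by translation are basic models for Type II singularities, and most of the known classification results concern the convex ones. It is therefore useful to know exactly what forces convexity. In this paper we determine how negative the least principal curvature may be assumed to be, in terms of the mean curvature.

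Write $e=e_{n+1}$. A {\it translator} is a connected immersed hypersurface $\Sigma^n\subset\R^{n+1}$ with a global unit normal $\nu$ such that
\begin{equation}\label{eq:tr}
H=\la\nu,e\ra ,
\end{equation}
where $H\nu$ is the mean curvature vector. Let $A$ be the second fundamental form and $\kappa_1\le\dots\le\kappa_n$ the principal curvatures, and put $\kappa_1^-=\max\{-\kappa_1,0\}$. We call $\Sigma$ {\it convex} if $\kappa_1\ge0$.

Spruck and Xiao \cite{SX} proved that complete translators in $\R^3$ with $H>0$ are convex. For $n\ge3$, convexity was obtained by Spruck and Sun \cite{SS} under uniform 2-convexity, and by Xie and Yu \cite{XY} under the pointwise condition $\kappa_1+\kappa_2>0$. Both conditions give the linear bound $|A|\le CH$. Lee, Naff and Zhu \cite{LNZ} later showed that this bound suffices, even for ancient flows, provided the entropy is finite and the curvature grows polynomially.

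Some hypothesis beyond $H>0$ is needed: D\'avila, del Pino and Wei \cite{DPW} constructed nonconvex entire translating graphs for $n\ge8$. For $n\le7$, Chow and Zhu \cite{CZ} recently proved that entire translating graphs are convex; see also Zhao \cite{Zhao}.

Since $H\le1$, a bound $\kappa_1\ge-CH^\theta$ with $\theta<1$ is weaker than a linear one. For $n\ge8$ let
\[
\gamma=\gamma_n=\tfrac12\big(n-3-\sqrt{n^2-10n+17}\,\big)\in(1,2]
\]
be the smaller root of $\gamma(n-3-\gamma)=n-2$. Set
\[
\theta_n=0\quad(n\le7),\qquad \theta_n=1/\gamma_n\quad(n\ge8).
\]
Thus $\theta_8=\frac12$, and $\theta_n<1$ for all $n$. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $\Sigma^n\subset\R^{n+1}$, $n\ge3$, be a complete immersed two-sided translator with $H>0$. Then $\Sigma$ is convex if and only if
\begin{equation}\label{eq:hyp}
\kappa_1^-=o(H^{\theta_n})\quad\text{as }H\to0,
\end{equation}
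that is, $\kappa_1^-/H^{\theta_n}\to0$ along every sequence of points on which $H\to0$.
\end{thm}

\begin{rmk}
We do not assume embeddedness, bounded curvature or finite entropy. Condition \eqref{eq:hyp} holds if $\kappa_1\ge-CH^\theta$ for some $\theta>\theta_n$. The case $\theta=1$ already contains \cite[Theorem 1.1]{XY} and the translator case of \cite[Theorem 1.3]{LNZ}. The latter result is used at the end of our argument.
\end{rmk}

For $n\ge8$, neither the exponent nor the little $o$ can be relaxed.

\begin{thm}\label{thm:ex}
For every $n\ge8$ and $\eps>0$ there is a nonconvex entire translating graph in $\R^{n+1}$ with $\limsup_{H\to0}|A|/H^{\theta_n}\le\eps$.
\end{thm}

\begin{rmk}
The existence of nonconvex entire translators is due to \cite{DPW}; the point of Theorem \ref{thm:ex} is the curvature bound in each dimension. For $3\le n\le7$, \eqref{eq:hyp} asks for no rate at all, and we do not discuss whether it can be omitted.
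\end{rmk}

The idea of the proof of Theorem \ref{thm:main} is this. If $|A|/H$ is unbounded, some rescalings of $\Sigma$ converge to a nonflat stable minimal hypersurface that splits off a line. This is impossible for $n\le7$. For $n\ge8$, $H$ then behaves like a positive Jacobi field on a stable cone, and so decays at least as fast as $|A|^{\gamma}$. Our treatment of limit flows follows White \cite{W00}, whose theory was adapted to entire translators with $n\le7$ in \cite{CZ}. We give proofs because we need all dimensions.

\section{Preliminaries}

This section sets up notation, states the results we quote, and proves the properties of limit flows that we need. Points of $\R^{n+1}$ are written $(x,z)\in\R^n\times\R$, and $r=|x|$.

\subsection{Translating solitons}
Let $J=\Delta+\la e,\na\,\cdot\,\ra+|A|^2$. It is well known that $JH=0$ and $JA=0$. For an ambient function $f$, \eqref{eq:tr} gives
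\begin{equation}\label{eq:J}
Jf=\tr_{T\Sigma}D^2f+\pa_zf+|A|^2f .
\end{equation}

\begin{lem}[Lee--Naff--Zhu {\cite[Theorem 1.3]{LNZ}}]\label{lem:LNZ}
A complete mean convex ancient mean curvature flow of hypersurfaces with finite entropy, bounded curvature and $|A|\le CH$ is convex.
\end{lem}

Since $|A|\le H+2(n-1)\kappa_1^-$, condition \eqref{eq:hyp} is equivalent to $|A|=o(H^{\theta_n})$. We assume it until the end of Section 3. In particular, $|A|\to0$ as $H\to0$.

\begin{lem}\label{lem:graph}
$\Sigma$ has bounded curvature and is the graph of a function $u$ over a domain $\Omega$, which is $\R^n$, a half-space or a slab. At each component of $\pa\Omega$, $u$ tends to $+\infty$ or to $-\infty$.
\end{lem}

\begin{proof}
Choose $c>0$ with $|A|\le1$ on $\{H\le c\}$. If $|A|$ were unbounded, point picking would give a complete nonflat minimal hypersurface with $\la\nu,e\ra\ge c$ wherever $A\ne0$, hence everywhere by analyticity. It would be an entire Lipschitz graph, contradicting Moser's Bernstein theorem. So $|A|$ is bounded. If $H(p_k)\to0$, every pointed limit of $\Sigma-p_k$ has $H\equiv0$ by the strong maximum principle, and so is a vertical hyperplane.

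The projection $\pi:\Sigma\to\R^n$ is a local diffeomorphism. Let $\varrho(p)$ be the radius of the largest ball $B$ about $\pi(p)$ over which $\pi$ has an inverse through $p$. If $\varrho(p)=\infty$, then $\Sigma$ is an entire graph. Otherwise $\varrho$ is finite and continuous, and for some unit vector $\xi$ the lift of $\pi(p)+s\xi$, $0\le s<\varrho(p)$, leaves every compact set. Along this lift $H\to0$, since $|A|$ is bounded. Also $\nu\to\pm\xi$. Indeed, otherwise a limit hyperplane would contain a horizontal direction pointing into $B$, and we would find points over a compact subset of $B$, in the graph over $B$, at which $H\to0$.

Let $\tau=\la x-\pi(p),\xi\ra-\varrho(p)$, and let $y$ be the component of $x-\pi(p)$ orthogonal to $\xi$. By the above, $z$ is eventually monotone and unbounded along the lift. Around its end, $\Sigma$ contains a graph $\tau=f(y,z)$ over the product of $\{|y|<1\}$ with a half-line, where $f_z\ne0$ and $f\to0$ uniformly as $|z|\to\infty$. For $p'$ near $p$, the lift from $p'$ in the direction $\xi$ enters this graph and diverges as $\tau\uparrow0$. Thus
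\[
\varrho(p')\le\varrho(p)-\la\pi(p')-\pi(p),\xi\ra ,
\]
so $\varrho$ is concave along lifted segments. In particular, on such a segment $\varrho$ is at least the smaller of its end values. Hence the set of points joined to a given point by a lifted segment is closed as well as open. So $\pi$ is injective and $\Omega=\pi(\Sigma)$ is convex. Since $\overline\Omega$ contains the projection of a limit hyperplane, $\Omega$ is a half-space or a slab. The last assertion follows from the graphs $\tau=f(y,z)$.
\end{proof}

\subsection{Stationary varifolds and quadratic cones}
A {\it shrinker} is an integral $n$-varifold that is stationary for the Gaussian area. A {\it quadratic cone} $\mC\subset\R^n$ is the cone over a minimal Clifford hypersurface of $\mathbb S^{n-1}$; on it, $|A|^2=(n-2)/r^2$. We use the following facts.

\begin{itemize}
\item[(F1)] (Wickramasekera \cite{Wic}.) Let $\mS$ be the class of stationary integral $n$-varifolds in $\R^{n+1}$ with stable regular part and no tangent cone made of three or more half-hyperplanes with a common boundary. Every $V\in\mS$ has $\dim\sing V\le n-7$. The class is compact under area bounds, and convergence is smooth, with multiplicity, near regular points of the limit.
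\item[(F2)] (Ilmanen \cite{I96}.) In a Riemannian $(n+1)$-manifold, if the supports of two stationary integral $n$-varifolds meet in an $\mH^{n-2}$-null set, then they are disjoint.
\item[(F3)] The supports of two nonzero shrinkers meet \cite[Corollary C.4]{CCMS}. A shrinker in $\{x_1\ge0\}$ is a multiple of $\{x_1=0\}$, since the Gaussian integral of $x_1$ vanishes.
\item[(F4)] Suppose a Brakke flow lies, locally, on one side of a connected smooth minimal hypersurface $U$. If its spacetime support meets $U\times\{t_0\}$, then it contains $U\times\{t\}$ for all earlier $t$. This is the strong maximum principle; Hopf's barrier argument applies because the support obeys the avoidance principle \cite{I94}. See \cite{SW} for the stationary case.
\item[(F5)] (J.~J.~Zhu \cite{Zhu}, extending Simons, Wu and Perdomo.) Let $\mC\subset\R^n$ be a nonplanar stationary hypercone with connected orientable regular part and singular set of codimension at least $7$. The bottom $\lambda_1$ of the Dirichlet spectrum of $-\Delta-|A|^2$ on its regular link satisfies $\lambda_1\le-(n-2)$, with equality only if $\mC$ is quadratic.
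\item[(F6)] (See \cite{AA,ES}.) On a quadratic cone, all Jacobi fields of degree one come from rotations. Consequently, a minimal cone whose link is sufficiently $C^{2,\alpha}$-close to a Clifford hypersurface is quadratic.
\end{itemize}

For $n\ge8$ put $d=n-1-2\gamma\ge3$ and
\[
\mB=\pa_z+\pa_r^2+\frac{d-1}{r}\pa_r .
\]
Suppose that part of a translator is the normal graph of $w$ over $\mC\times\R$, with $\mC$ quadratic, and that $\|w\|:=|w|/r+|\na w|+r|\na^2w|$ is small. For $f=r^{-\gamma}\varphi(r,z)$, \eqref{eq:J} then gives
\begin{equation}\label{eq:Jcone}
Jf=r^{-\gamma}(\mB\varphi+\varphi_{zz})+O(\|w\|)\big(|D^2f|+r^{-2}|f|\big).
\end{equation}

\subsection{Limit flows}
Let $K$ be the closure of the epigraph of $u$, and let $S=\pa K$. Thus $S$ consists of $\Sigma$ and at most two vertical hyperplanes. Extend $-\nu$ to $\Omega\times\R$ by vertical translation, and to each complementary half-space as the outer normal of $\Omega$. This unit field has nonnegative divergence, so
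\begin{equation}\label{eq:one}
\mH^n(S\cap G)\le\mH^n(\pa G\setminus\operatorname{int}K)
\end{equation}
for bounded open Lipschitz sets $G$. In particular, area ratios and entropy are bounded in terms of $n$.

For $Y\in\R^{n+1}$ and $R>0$, the family $S^{Y,R}_t=R^{-1}(S-Y)+Rte$, $t\in\R$, is a mean curvature flow. A {\it limit flow} is a Brakke limit $\mu=(\mu_t)_{t\in\R}$ of flows $S^k=S^{Y_k,R_k}$. This class is closed under spacetime translations, parabolic dilations and limits. We freely use Huisken's monotonicity formula \cite{Hui} and White's local regularity theorem \cite{W05}. If $R_k\to\infty$, then $\mu$ is vertically invariant, because $S^k_t+se=S^k_{t+s/R_k}$.

The spacetime tracks converge to $\spt\mu$. After passing to a subsequence, each component of the complement of $\spt\mu$ is {\it interior} or {\it exterior}, according to whether its points eventually lie in the rescaled sets $K$. Let $I_t$ be the time slices of the interior, and $K_t$ those of the complement of the exterior. Both decrease in $t$. We have
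\begin{equation}\label{eq:lim}
\mu_t(G)\le\mH^n(\pa G\setminus I_t),\qquad \int_\R\int_G|\vec H|\,d\mu_t\,dt\le|G|,
\end{equation}
the second because $\Sigma+te$ sweeps out each point at most once. By the second inequality and Brakke's inequality, the time translates of $\mu$ converge to static limit flows $\mu_{\pm\infty}$ given by stationary varifolds. Their regions are $K_{+\infty}=\bigcap K_t$ and $K_{-\infty}=\overline{\bigcup K_t}$.

\begin{lem}\label{lem:static}
Suppose a limit flow equals a stationary varifold $V$ on an open time interval.
\begin{enumerate}
\item The multiplicity at a regular point is the number of exterior sides, and $V\in\mS$.
\item The components of $\reg V$ are two-sided and have disjoint closures. A smooth hypersurface contained in $\spt V$ lies in $\reg V$.
\item There is $\delta(n)>0$ such that a component of $\reg V$ is a hyperplane if, for a sequence $R\to\infty$, its part in $B_R$ lies within $\delta(n)R$ of some hyperplane.
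\end{enumerate}
\end{lem}

\begin{proof}
Apply \eqref{eq:lim} to thin tubes about $\reg V$. The multiplicity is at most the number of exterior sides. If it is one, convergence is smooth and exactly one side is exterior. This gives the first claim. Tubes of radius $s\phi+s^3$, with $\phi\ge0$ compactly supported and $s\downarrow0$, give the stability inequality.

Suppose a tangent cone consists of at least three half-hyperplanes. It is again a limit flow, and by stationarity all its wedges have angle less than $\pi$. Its total multiplicity is $2m$, where $m$ is the number of exterior wedges. Let $G$ be the product of a large cube with the polygon whose vertices are the unit conormals. Then \eqref{eq:lim} bounds $2m$ by the sum of $m$ chords, each shorter than $2$. This is absurd, so $V\in\mS$.

The complement of $\sing V$ is simply connected, which gives two-sidedness. In any open set, each component of $\reg V$ defines a stationary varifold, so (F2) gives the rest of (2). In (3), (F1) gives $|A|\le C/R$ on $B_{R/2}$.
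\end{proof}

\begin{lem}\label{lem:plane}
Let $\mu$ be a limit flow of entropy at most $2$, and $\Pi$ a hyperplane contained in every $K_t$. Then $\mu$ is a static sum of hyperplanes parallel to $\Pi$.
\end{lem}

\begin{proof}
We first prove the conclusion for $t<T$ under an extra assumption: at each point of $\spt\mu\cap(\Pi\times(-\infty,T))$, some tangent flow is a multiple of a hyperplane parallel to $\Pi$ at negative times.

If the density at one such point is $2$, equality in the monotonicity formula gives $\mu_t=2\Pi$ at earlier times. Then $K_t=\Pi$ for all $t$, and we are done. Otherwise $\mu$ is smooth near these points and lies locally on one side of $\Pi$. Contact persists at later times, so $\mu$ agrees with $\Pi$ near each of them, by the strong maximum principle. Hence, for $t<T$, $\mu$ is the sum of flows $\mu^\pm$ in the two open half-spaces and at most one copy of $\Pi$. By (F3), the blow-downs of $\mu^\pm$ are multiples of a hyperplane. If one had multiplicity two, the other summands would vanish and the opposite half-space would be interior, contradicting Lemma \ref{lem:static}(1). So each of $\mu^\pm$ is zero or has entropy one, and the conclusion follows.

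Next let $\mu$ be self-similar for $t<0$ about a point of $\Pi$. A tangent flow at a point of $\Pi\times(-\infty,0)$ is a static cone whose region contains a translate of $\Pi$ through the vertex. Its regular part is connected by Lemma \ref{lem:static}(2), meets this hyperplane by (F2), and cannot cross it. So it equals this hyperplane. The extra assumption thus holds with $T=0$, and $\mu$ is a multiple of $\Pi$ for $t<0$.

Applying this to the tangent flows of a general $\mu$ verifies the extra assumption with $T=\infty$.
\end{proof}

\begin{lem}\label{lem:sheet}
Suppose $S^k\to\mu$, and some tangent flow of $\mu$ at $X_0$ is a static hyperplane with multiplicity. Then near $X_0$ the flows $S^k$ consist of one or two smoothly converging sheets. In particular, this holds at $d\mu_t\,dt$-almost every point.
\end{lem}

\begin{proof}
The last sentence follows from the first by White's stratification theorem \cite{W97}. By a diagonal argument and local regularity, it suffices to treat the case that $\mu$ itself is a static double hyperplane.

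Fix a small $\delta>0$. Call a flow {\it thin} at $(X,s)$ if, after moving $X$ to the origin and dilating by $1/s$, the set $K_{-1}\cap B_{1/\delta}$ lies within $\delta$ of a hyperplane through $0$, and $K_1$ meets $\overline B_\delta$. This hyperplane is determined up to a small angle, since a Brakke flow supported in a codimension two plane vanishes. We also have White's expanding hole property: if $K_0\cap B_{1/\delta}$ lies within $\delta$ of a hyperplane through $0$, then
\begin{equation}\label{eq:hole}
K_0\cap B_1=\emptyset\quad\Longrightarrow\quad K_1\cap B_2=\emptyset .
\end{equation}
Indeed, a limit of such flows as $\delta\to0$ is supported for $t>0$ in a hyperplane with a disc removed, so it vanishes by the constancy theorem.

Let $X$ range over the track of $S^k$ in a fixed compact set. Let $s_k(X)$ be the infimum of those $s$ for which the flow is thin at $X$ on all scales in $[s,1]$. Then $0<s_k(X)\to0$ uniformly. Let $\mu'$ be a limit of rescalings about points $X_k$ by $1/s_k(X_k)$. It has entropy at most $2$, and inherits thinness at the origin on all scales $s\ge1$.

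If $K'_{t_1}$ missed $B_1$ for some $t_1>0$, iterating \eqref{eq:hole} would show that $K'_{t_1+4^i/3}$ misses $B_{2^i}$. For large $i$ this contradicts thinness at scale $2^i$. So $K'_{+\infty}\ne\emptyset$, and it contains a hyperplane by Lemma \ref{lem:static}(3). By Lemma \ref{lem:plane}, $K'_t$ is a static slab of width at most $2\delta$. The width is at least $\delta/4$, as otherwise thinness would persist down to scale $s_k(X_k)/2$.

Thus, for large $k$ and every $X$, the flow at scale $s_k(X)$ is smoothly close to the boundary of such a slab. In particular, $s_k$ is comparable to $s_k(X)$ within distance $s_k(X)$ of $X$. Orient the approximating hyperplanes consistently from scale $1$ down to scale $s_k(X)$, and give $X$ the sign obtained by comparing this orientation with the inner normal at $X$. The sign is locally constant, and it is opposite on the two faces of each slab. So $S^k$ splits into two smooth flows, each converging to the whole hyperplane. Each has limit multiplicity one, and local regularity applies.
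\end{proof}

\begin{lem}\label{lem:persist}
Suppose $S^k\to\mu$, and pieces of $S^k$ converge smoothly near $(X_0,t_0)$ to a flow with $H=0$ and $A\ne0$ at that point. Then these pieces extend to sheets converging smoothly to $N\times(-\infty,t_0)$, where $N$ is a component of $\reg\mu_{-\infty}$. Near this set, $\mu$ equals $N$ with constant multiplicity one or two. Moreover, $R_k\to\infty$.
\end{lem}

In this situation we call $N$ a {\it static sheet} of $\mu$. It is nonflat and vertically invariant.

\begin{proof}
By the strong maximum principle, the limit piece is a static minimal disc $U$ for $t\le t_0$. Let $U_k$ be the approximating discs at time $t_0$. For $t<t_0$, $S^k_t$ is disjoint from $U_k$. So, in a small ball, its part on the outer side of $U_k$ is a flow by itself. By (F4) applied to the limit of these parts, $U\times(-\infty,t_0)\subset\spt\mu$, after shrinking $U$. Hence $U$ lies in a component $N$ of $\reg\mu_{-\infty}$.

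Since $K_t\subset K_{-\infty}$, the flow $\mu$ lies locally on one side of $N$. By (F4), $N\times(-\infty,t_0)\subset\spt\mu$. By (F3), tangent flows at points of this set are multiples of a hyperplane at negative times. They contain that hyperplane at all times, and so are static. Lemma \ref{lem:sheet} gives smooth convergence, and by the strong maximum principle and the nesting of $K_t$ the limit sheets equal $N$.

Finally, $H/|A|\to0$ at points tending to $(X_0,t_0)$. Before rescaling, $|A|$ is bounded, so $H\to0$ and hence $|A|\to0$ at these points. Thus $R_k\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We start with two lemmas. The first produces a static sheet. The use of a high power to absorb gradient terms, together with a Gaussian weight, is in the spirit of \cite{LNZ}; compare also \cite{Zhao}.

\begin{lem}\label{lem:exists}
If $|A|/H$ is unbounded, then some limit flow has a static sheet.
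\end{lem}

\begin{proof}
Let $\xi$ be a unit tangent vector. Since $\na A$ is totally symmetric, pairing it with the symmetrization of $A\otimes\xi$ gives
\[
(\na_\xi|A|)^2\le\tfrac13\big(1+2|A\xi|^2/|A|^2\big)|\na A|^2 .
\]
Hence $|\na A|^2\ge(1+c_0)|\na|A||^2$ wherever $H\le|A|/2$, with $c_0=c_0(n)\in(0,1)$. Fix $\ell\ge2/c_0$. Choose $p_k$ with $|A|(p_k)/H(p_k)\to\infty$, and put
\[
\delta=H(p_k),\qquad m=\sup_\Sigma\frac{|A|}{(1+H/\delta)^{1+1/\ell}},\qquad f=\frac{(|A|/m)^\ell}{(1+H/\delta)^{\ell+1}} .
\]
Then $m/\delta\to\infty$ and $\sup f=1$. On $\{f\ge\frac12\}$ we have $|A|\ge m/2$ and $H/|A|\le2\delta/m$.

Write $a=\na\log|A|$ and $b=\na\log(H+\delta)$. Along the flow $\Sigma+te$, on $\{f\ge\frac12\}$ and for large $k$,
\[
\frac{(\pa_t-\Delta)f}{f}\le|A|^2\Big(\ell-\frac{(\ell+1)H}{H+\delta}\Big)+\ell(1-c_0)|a|^2-(\ell+1)|b|^2-|\ell a-(\ell+1)b|^2 .
\]
The last two terms add up to at most $-\ell^2|a|^2/(\ell+2)$, so the gradient terms have nonpositive sum. The first term is positive only if $H<\ell\delta$, and there $|A|\le Cm$. Therefore $(\pa_t-\Delta)(f-\frac12)_+\le Cm^2$ weakly.

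Rescale with $R_k=1/m$ about a point where $f\ge\frac34$. By the monotonicity formula, the Gaussian integral of $(f-\frac12)_+$ is at least $\frac18$ for $-c\le t<0$, with $c>0$ independent of $k$. Pass to a limit flow. By Lemma \ref{lem:sheet}, convergence is smooth off a closed null set. So the sets $\{f\ge\frac12\}$ accumulate at a point of smooth convergence. There a limit sheet has $|A|\ge\frac12$ and $H=0$.
\end{proof}

The second lemma is a parabolic form of the decay of positive Jacobi fields on cones; compare Simon \cite{Sim}.

\begin{lem}\label{lem:decay}
Let $n\ge8$, and let $\mC\times\R$ be a static sheet with $\mC$ a cone. Let $\omega,\omega'\in\mC$ be unit vectors and $0<\beta<\gamma$. Every solution $h\ge0$ of $\pa_th=\Delta h+|A|^2h$ on $\mC\times(-\infty,-1)$ satisfies
\[
h(L\omega',-L^2)\le CL^{-\beta}h(\omega,-2)\qquad(L\ge C),
\]
with $C$ independent of $h$. If $\mC$ is quadratic, then $C=C(n,\beta)$. If it is not, the estimate also holds for some $\beta>\gamma$.
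\end{lem}

\begin{proof}
By (F5), it suffices to treat $\beta\in(0,\frac{n-3}2)$ with $\beta(n-3-\beta)<-\lambda_1$. Choose a compact smooth domain in the regular link whose first Dirichlet eigenvalue is at most $-\beta(n-3-\beta)$, with eigenfunction $\phi\ge0$. Then $\varphi(r,t)=r^\beta\int h(r\,\cdot,t)\phi$ satisfies
\[
\varphi_t\ge\varphi_{rr}+\frac{d'-1}{r}\varphi_r,\qquad d'=n-1-2\beta>2 .
\]
The Harnack inequality gives $\varphi(L,t)\ge M:=cL^\beta h(L\omega',-L^2)$ for $-L^2/2\le t\le-3$. By comparison on $[1,L]\times[-L^2/2,-3]$,
\[
\varphi\ge\frac M2\Big(1+\frac{r^2+4t}{L^2}-2r^{2-d'}\Big).
\]
Fix $r_*$ with $r_*^{2-d'}=\frac14$. For large $L$ we get $M\le8\varphi(r_*,-3)\le Ch(\omega,-2)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}
Convexity trivially implies \eqref{eq:hyp}. Conversely, assume \eqref{eq:hyp}. By Lemmas \ref{lem:LNZ} and \ref{lem:graph} and by \eqref{eq:one}, it suffices to bound $|A|/H$. Suppose it is unbounded. By Lemma \ref{lem:exists}, some limit flow has a static sheet.

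\subsection*{Case 1: $n\le7$}
By Lemma \ref{lem:static}(3), a tangent cone at infinity of the sheet is nonplanar. It is vertically invariant, so its singular set contains a line. This contradicts (F1).

\subsection*{Case 2: $n\ge8$}
Now $|A|^\gamma\le CH$ on $\Sigma$, and $|A|^\gamma/H\to0$ whenever $|A|\to0$.

\smallskip
\noindent{\it Step 1: a quadratic cone appears.}
Call a point of a flow {\it $\eta$-regular} if $|A|\ge\eta$ there and, for times within $\eta$, the sheet through it is a graph with gradient at most $1$ over a disc of radius $\eta$ centered at the point. By (F1), the nonplanar vertically invariant cones in $\mS$ that obey our area bounds form a compact family. So we can fix a small $\eta$ such that each of them has a $2\eta$-regular point $(\omega,0)$ with $|\omega|=1$, with gradient bound $\frac12$. For quadratic cones we may assume that every $\omega$ works.

Let $\Theta^*$ be the supremum of the entropies of limit flows that have a static sheet. Let $\Theta(Y,s)$ be the Gaussian density ratio of $S+te$ at $(Y,0)$ and radius $s$. Consider triples $(Y,R,p)$ with $p=Y+(R\omega,R^2)\in\Sigma$ and $|\omega|=1$. The point $p$ corresponds to $(\omega,0)\in S^{Y,R}_{-1}$. Call the triple {\it $\eps$-admissible} if this point is $\eta$-regular and
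\[
\Theta(Y,\eps R)\ge\Theta^*-\eps,\qquad RH(p)\le\eps .
\]
Such triples exist for every $\eps>0$. To see this, take a limit flow with entropy greater than $\Theta^*-\eps$ and a static sheet $N$. Take $L$ so large that its density ratio at radius $\eps L$ exceeds $\Theta^*-\eps$ and $L^{-1}N$ is close to a tangent cone at infinity. Then use the flows $S^{Y_k,LR_k}$ with $k$ large.

Let $\mu$ be a limit of the flows $S^{Y_k,R_k}$ of $\eps_k$-admissible triples, with $\eps_k\to0$. Lemma \ref{lem:persist} gives a static sheet $N$, with $t_0=-1$. So $\mu$ has entropy at most $\Theta^*$, and is therefore self-similar for $t<0$. Thus $\mu_{-\infty}$ is a cone, and $N=\mC\times\R$ is its regular part. Let $j$ be the multiplicity of $N$. For $t<-1$ the support of $\mu_t-jN$ misses $N$, so (F2) and (F3) give
\begin{equation}\label{eq:cone}
\mu_t=j\,(\mC\times\R)\quad(t<0),\qquad j\in\{1,2\}.
\end{equation}
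By the Harnack inequality, on the sheet through $p_k$ the functions $H/H(p_k)$ subconverge for $t<-1$. The limit $h$ is vertically invariant and is as in Lemma \ref{lem:decay}.

Let $q(\eps)$ be the infimum of $R^\gamma H(p)$ over $\eps$-admissible triples. It is positive, because $H(p)\ge c|A|^\gamma(p)\ge c(\eta/R)^\gamma$. Choose the triples above so that $R_k^\gamma H(p_k)\le2q(\eps_k)$. Let $(\omega',0)$ be a $2\eta$-regular point of $N$ as above, and fix $L\ge2$. Form triples $(Y_k,LR_k,p_k')$ from points of the sheet tending to $(L\omega',0)$ at time $-L^2$. For large $k$, either $LR_kH(p'_k)>\eps_k\ge R_kH(p_k)$, or the new triple is $\eps_k$-admissible. In both cases we obtain $h(L\omega',-L^2)\ge\frac12L^{-\gamma}$. By Lemma \ref{lem:decay}, $\mC$ is quadratic.

\smallskip
\noindent{\it Step 2: the blow-downs of $\Sigma$.}
Call a triple {\it nearly quadratic} if at time $-1$ the sheet through $p$ contains a graph of $C^3$ norm at most $\eps_0$ over the part $\{\frac12\le r\le2,\ |z|\le1\}$ of the cylinder over a quadratic cone. Step 1 gives nearly quadratic $\eps$-admissible triples for arbitrarily small $\eps$. For small $\eps_0$, (F6) shows that $\mC$ in \eqref{eq:cone} is quadratic for every limit of such triples. In that case also $h(\omega,-2)\le C(n)$.

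Fix $\beta\in(1,\gamma)$. By Lemma \ref{lem:decay} with a slightly larger exponent, there is $L$ such that all these limits satisfy $h(L\omega,-L^2)\le\frac12L^{-\beta}$. So, by compactness, if $\eps$ is small, each nearly quadratic $\eps$-admissible triple $(Y,R,p)$ is followed by another one, $(Y,LR,p')$, with $H(p')\le L^{-\beta}H(p)$. Iterate, and translate $Y$ to the origin. We obtain nearly quadratic triples $(0,R_i,p_i)$ with
\begin{equation}\label{eq:chain}
R_i=L^iR,\qquad H(p_i)\le CR_i^{-\beta}.
\end{equation}
Limits of $S^{0,R_i}$ are self-similar and have a static sheet. By the argument above, every blow-down of $S+te$ has the form \eqref{eq:cone} with $\mC$ quadratic. The set of blow-downs is connected, so $j$ is the same for all of them.

Suppose $j=2$, and let $w_i$ be the unscaled separation of the two sheets at $p_i$. Normalized separations subconverge to solutions of the linear equation in Lemma \ref{lem:decay}. So $w_{i+l}\le w_i/2$ for a fixed $l$ and all large $i$. On the other hand, near $p_i$ the sheets move towards each other with speed $H\ge c|A|^\gamma\ge cR_i^{-\gamma}$ for a time $R_i^2/2$ without meeting. Hence $w_i\ge cR_i^{2-\gamma}\ge c$, a contradiction.

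So $j=1$. By local regularity, convergence to the blow-downs is smooth near $\{r>0,\ t\le0\}$. Thus, for any fixed $\Lambda$, the set $\Sigma\cap\{-r\le z\le\Lambda r^2\}$ is smoothly close at scale $r$ to the cylinder over a quadratic cone when $r$ is large. On this set $|A|\le C/r$ and $rH\to0$.

\smallskip
\noindent{\it Step 3: decay of $H$.} We claim that for large $r$,
\begin{equation}\label{eq:Hdecay}
H\le Cr^{-\beta}\quad\text{on }\Sigma\cap\{-r/2\le z\le4r^2\}.
\end{equation}
For any fixed $M$, \eqref{eq:chain} and the Harnack inequality give this where $z\ge r^2/2M$. On $D=\Sigma\cap\{r\ge r_0,\ -r\le z\le r^2/2M\}$ consider the positive functions
\[
f_s=r^{-s}(1-Mz/r^2)\quad(s=0,\beta),\qquad g=\exp(-(z+r)/4).
\]
By \eqref{eq:J}, $Jf_s\le(C+CM/r-M)r^{-s-2}$ and $Jg\le(|A|^2-\frac18)g$. These are negative if $M$ and then $r_0$ are large. For large $C'$, the function $(H-C'f_\beta-g)/f_0$ is nonpositive on $\pa D$, has nonpositive upper limit at infinity, and has no positive interior maximum. This proves \eqref{eq:Hdecay}.

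\smallskip
\noindent{\it Step 4: a rate of convergence.}
Let $\Gamma=\Sigma\cap\{z=0\}$. Since $A(\na z,\cdot)=-\na H$, the mean curvature of $\Gamma$ in $\R^n$ is $|\na z|^{-1}H+|\na z|^{-3}\la\na H,\na z\ra$. By \eqref{eq:Hdecay} and interior parabolic estimates, it is $O(r^{-\beta})$, and so are its scaled derivatives. We use integrability in the manner of Allard and Almgren \cite{AA}.

For large $i$, let $E_i$ be the least $C^2$ norm of $2^{-i}\Gamma$ as a graph over the part $\{1\le r\le4\}$ of a quadratic cone. Then $E_i\to0$. Choose $\sigma_0\in(0,\beta-1)$ such that $1$ is the only degree of a homogeneous Jacobi field in $[1-\sigma_0,1+\sigma_0]$. Suppose $2^{\sigma_0l_k}E_{l_k}\to\infty$, and let $i_k$ maximize $2^{-\sigma_0|i-l_k|}E_i$. Then
\[
2^{\sigma_0i_k}E_{i_k}\to\infty,\qquad E_i\le2^{\sigma_0|i-i_k|}E_{i_k}\quad\text{for all }i.
\]
Write $2^{-i_k}\Gamma$ as a graph over the optimal cone, and divide by $E_{i_k}$. A subsequence converges in $C^2_{\rm loc}$ to a Jacobi field bounded by $C(r^{1+\sigma_0}+r^{1-\sigma_0})$. By separation of variables and (F6), it comes from a rotation. Rotating the cones accordingly reduces the norm to $o(E_{i_k})$, a contradiction. So $E_i\le C2^{-\sigma_0i}$. The optimal cones therefore converge to a cone $\mC$, and the end of $\Gamma$ is a graph over $\mC$ of size $O(r^{1-\sigma_0})$.

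\smallskip
\noindent{\it Step 5: beyond the parabolic region.}
We claim that for some $\sigma\in(0,1)$ and $r_0$, $\Sigma$ contains a graph over $\mC\times\R$ with
\begin{equation}\label{eq:wide}
\|w\|\le Cr^{-\sigma}\quad\text{on }\{r\ge r_0,\ 0\le z\le 2r^{2+\sigma}\}.
\end{equation}
Fix a small $\eps_1$. For large $T$ let $W_s=\{r\ge s,\ 0\le z\le T+r^2\}$. By Steps 2 and 4, the sheet through $\Gamma$ is a graph with $\|w\|\le\eps_1$ over $W_s$ when $s=\sqrt T$. Suppose this holds for some $s$ with $(20s)^{2+\sigma}\ge T$.

Regard $H$ as a function on $\mC\times\R$. If $r\ge2s$ and $4r^2\le z\le T+s^2$, the parabolic Harnack inequality gives $H(x,z)\le CH(2x,z-r^2)$. After at most $C+\sigma\log_2s$ such steps we reach the region of \eqref{eq:Hdecay}. Hence $H\le Cs^{C\sigma-\beta}$ on $\{2s\le r\le8s,\ 0\le z\le T+s^2\}$. Since $|w_z|\le2H$, integration from $z=0$ gives
\begin{equation}\label{eq:w}
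|w|\le Cs^{1-\sigma_0}+Cs^{2-\beta+C\sigma}\le s^{1-\sigma}
\end{equation}
on this set, if $\sigma$ is small and $T$ is large.

It follows that, for large $T$, the graph extends to $W_{s/2}$ with $\|w\|\le\eps_1$. Indeed, suppose this fails at heights $z_k\le T_k+s_k^2$, with $s_k\to\infty$. By Steps 2 and 4 we may assume $z_k\ge s_k^2$. Rescale with $Y_k=(0,z_k-s_k^2/2)$ and $R_k=s_k$. By \eqref{eq:w}, pieces of these flows converge smoothly to $\mC\times\R$ near $r=3$, $t=0$. By Lemma \ref{lem:persist} and unique continuation, they extend to sheets converging smoothly to $(\mC\setminus\{0\})\times\R$ for all $t<0$. At $t=-\frac12$ this contradicts the failure.

We may thus halve $s$ for as long as $(20s)^{2+\sigma}\ge T$. For a given $r$ take $T=2r^{2+\sigma}$. Then \eqref{eq:w} and interior estimates give \eqref{eq:wide}.

\smallskip
\noindent{\it Step 6: a barrier for $H$.}
Put $\tau=\sigma/10$ and $\varphi_1=r^{-1/2}(r^2+z)^{1/4-\tau/2}$. As $d\ge3$, for $z\ge0$ we have
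\[
\mB\varphi_1\le-\frac{\varphi_1}{4r^2}+\frac{C\varphi_1}{r^2+z}\le-\frac{\varphi_1}{8r^2}+Cr^{-\tau-2},\qquad \mB r^{-\tau}=-\tau(d-2-\tau)r^{-\tau-2}.
\]
So $\varphi=r^{-\tau}+b\varphi_1$ satisfies $\mB\varphi\le-c\varphi/r^2$ for a small $b>0$. On the part of the graph \eqref{eq:wide} where $r\ge r_1$ and $0\le z\le r^{2+\sigma}$, define
\[
\psi=r^{-\gamma}\big(1-r_1^\tau\varphi-\exp(-z/2)\big).
\]
Take $r_1$ large. By \eqref{eq:Jcone}, $J(r^{-\gamma}\exp(-z/2))<0$ and
\[
J\psi\ge r^{-\gamma-2}(c\varphi-Cr^{-\sigma})>0 .
\]
We have $\psi\le0$ on the boundary; for $z=r^{2+\sigma}$ this is because $\varphi_1\ge r^{\sigma/10}$ there. Also $\psi>0$ far out along $z=r^2$. Finally, $\psi/H\le C|A|^\gamma/H\to0$ as $r\to\infty$. So $\psi/H$ has a positive interior maximum, which is impossible since $J\psi>0=JH$.

Both cases are contradictory, and Theorem \ref{thm:main} follows. \hfill$\Box$

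\section{Proof of Theorem \ref{thm:ex}}

Let $n\ge8$ and $l=\lfloor n/2\rfloor$, and let $\mC$ be the quadratic cone invariant under $O(l)\times O(n-l)$. All objects in this section have this symmetry. The cone is strictly minimizing. By Hardt and Simon \cite{HS} (see also \cite{ES}), its two sides are foliated by the dilates of two smooth minimal hypersurfaces. At infinity these are graphs over $\mC$ of $\pm r^{-\gamma}(1+O(r^{-\alpha}))$, where we may take $0<\alpha\le\frac12$.

Let $F(x)$ be homogeneous of degree $1+\gamma$, equal to $\pm1$ on these two leaves and to $0$ on $\mC$. Let $v(x)$ be $r^\gamma$ times the signed distance to $\mC$.

Fix $a\ge1$. Constants $C,c,L$ depend only on $n$, but $o(1)$ terms and the meaning of ``large $R$'' may depend on $a$. Put
\[
P=z-\frac{r^2}{2d},\qquad Q_R(\zeta)=\{r\le R,\ |z-\zeta|\le R^2\},\qquad\rho=\rho(R)=(aR^2)^{1/(1+\gamma)} .
\]
Then $\mB P=0$, and $\rho/R\to0$ polynomially. By homogeneity,
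\begin{equation}\label{eq:vF}
|v|\le CaR^2,\qquad|v-F|\le CaR^2(\rho/r)^\alpha\qquad\text{where }|F|\le10aR^2 .
\end{equation}
Consider a hypersurface $\{v=\Phi(r,z)\}$ in $\{r\ge L\rho\}$, with $L$ large, such that
\begin{equation}\label{eq:der}
|\pa_r^i\pa_z^j\Phi|\le CaR^2r^{-i-2j}\qquad(i+j\le2).
\end{equation}
It is a graph over $\mC\times\R$ with $\|w\|\le C(\rho/r)^{1+\gamma}$. With $\nu$ pointing into $\{v<\Phi\}$, linearization gives
\begin{equation}\label{eq:lin}
r^\gamma(\la\nu,e\ra-H)=\mB\Phi+O\big(aR^2r^{-2}(\rho/r)^2\big).
\end{equation}
For large $L$, this error is dominated by $-\mB$ applied to $aR^2(L\rho/r)^\alpha$.

The equation $\mB\Psi=0$ is the radial heat equation in dimension $d$, with time $-z$. Its bounded solutions are smooth in $(r^2,z)$, with interior derivative bounds in terms of the $L^2(r^{d-1}dr\,dz)$ norm. The Bessel heat kernel shows this for non-integer $d$ as well.

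For large $T$, round off the corners of $\{r<2T,\ |F|<3aT^2\}\subset\R^n$ to get a smooth weakly mean convex domain. On it, solve the Dirichlet problem for the translator equation \cite{Ser} with boundary values $F/a+r^2/2d$. The graph $\Sigma_T$ has $F=aP$ on its boundary. Comparison with horizontal hyperplanes and bowl solitons gives $|z|\le CT^2$ on $\Sigma_T$. With $R=T$, \eqref{eq:lin} shows that the hypersurfaces
\[
v=aP\pm\big(CaT^2(L\rho/r)^\alpha+s\big),\qquad 0\le s\le CaT^2,\quad r\ge L\rho,
\]
are strict barriers. Decreasing $s$ to $0$ and using \eqref{eq:vF} on the boundary, we obtain
\begin{equation}\label{eq:start}
|v-aP|\le CaT^2(\rho(T)/r)^\alpha\quad\text{on }\Sigma_T .
\end{equation}

In $Q_T(0)$, $\Sigma_T$ bounds the region $K$ formed by its epigraph and $\{F\le-3aT^2\}$. Inequality \eqref{eq:one} holds there: extend $-\nu$ to $\{F\ge3aT^2\}$ by the unit normal of the leaves. So limits of rescalings satisfy \eqref{eq:lim}. Say that $\Sigma_T$ is {\it trapped} in $Q_R(\zeta)\subset Q_T(0)$ if
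\[
\{F<-10aR^2\}\subset K\subset\{F\le10aR^2\}\quad\text{in }Q_R(\zeta).
\]

\begin{lem}\label{lem:approx}
Suppose $\Sigma_T$ is trapped in $Q_R(\zeta)$, with $R$ large. Then in $Q_{R/2}(\zeta)\cap\{r\ge L\rho\}$ it has the form $\{v=\Phi\}$, where $\Phi$ satisfies \eqref{eq:der}. Moreover, there is a solution of $\mB\Psi=0$ with $|\Psi|\le CaR^2$ such that
\begin{align}
|v-\Psi|&\le CaR^2(\rho/r)^\alpha&&\text{on }\Sigma_T\cap Q_{R/2}(\zeta),\label{eq:ap1}\\
|F-\Psi|&=o(R^2)&&\text{on }\Sigma_T\cap Q_{R/4}(\zeta),\label{eq:ap2}
\end{align}
uniformly in $T$ and $\zeta$ as $R\to\infty$.
\end{lem}

\begin{proof}
At a point with $r\ge L\rho$, the flow at scale $cr$ lies in a thin slab with one side in $K$. By \eqref{eq:one} and local regularity it is a smooth graph. Interior parabolic estimates give \eqref{eq:der}, since $\pa_z=-\pa_t$ along the flow.

Let $\Psi$ solve $\mB\Psi=0$ with the values of $\Phi$ on the top and side of $Q_{R/2}(\zeta)$, extended by a constant for $r<L\rho$. Then \eqref{eq:ap1} is trivial for $r\le L\rho$. For $r\ge L\rho$ it follows from \eqref{eq:lin} and the maximum principle, with barrier $CaR^2(L\rho/r)^\alpha$.

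Suppose \eqref{eq:ap2} fails at points $(x_k,z_k)$, with $R\to\infty$. By \eqref{eq:vF} and \eqref{eq:ap1}, $|x_k|/\rho$ is bounded. We may assume $\Psi(0,z_k)/aR^2\to c_*$. Rescale the flows about $(0,z_k)$ by $1/\rho$. The limit $\mu$ is eternal and vertically invariant, and $|F-c_*|\le Cr^{-\alpha}$ on its support at all times.

The same bound holds for the stationary varifolds $\mu_{\pm\infty}$. If $F\not\equiv c_*$ on the support of one of them, then $F$ attains an extremum $c'\ne c_*$ there. By (F4), together with (F2) when $c'=0$, the support contains the whole leaf $\{F=c'\}$. This contradicts the bound. Hence $\mu_{+\infty}$ and $\mu_{-\infty}$ both bound the region $\{F\le c_*\}$. By nesting, $\mu$ is supported on $\{F=c_*\}$, contrary to the choice of $(x_k,z_k)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:ex}.}

\smallskip
\noindent{\it Step 1: iteration.}
Suppose $\Sigma_T$ is trapped in $Q_R(\zeta_R)$, and that
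\begin{equation}\label{eq:ind}
|v-a_R(P-\zeta_R)|\le\eps_R\,aR^2(R/r)^\alpha\quad\text{on }\Sigma_T\cap Q_R(\zeta_R),
\end{equation}
with $a/2\le a_R\le2a$. By \eqref{eq:start}, this holds for $R=T$ with $\zeta_T=0$, $a_T=a$ and $\eps_T=C(\rho/T)^\alpha$.

Put $\eps'=\eps_R+(\rho/R)^\alpha$. By Lemma \ref{lem:approx}, $|\Psi-a_R(P-\zeta_R)|\le C\eps'aR^2(R/r)^\alpha$. Interior estimates and the equation $\mB\Psi=0$ give, on $Q_{R/4}(\zeta_R)$,
\[
\Psi=b+(a_R+b')(P-\zeta_R)+O\big(\eps'aR^{-2}(r^2+|z-\zeta_R|)^2\big),
\]
where $|b|\le C\eps'aR^2$ and $|b'|\le C\eps'a$. For a small $\lambda>0$ put $a_{\lambda R}=a_R+b'$ and $\zeta_{\lambda R}=\zeta_R-b/a_{\lambda R}$. If $\eps'$ is small in terms of $\lambda$, then $Q_{\lambda R}(\zeta_{\lambda R})\subset Q_{2\lambda R}(\zeta_R)$, and \eqref{eq:ind} holds at scale $\lambda R$ with
\[
\eps_{\lambda R}=C\lambda^2\eps_R+C\lambda^{-3}(\rho/R)^\alpha .
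\]
Also $|\Psi|\le5a\lambda^2R^2$ on the new cylinder. So, by \eqref{eq:ap2}, $\Sigma_T$ is trapped in it if $R$ is large.

Fix $\lambda$ with $C\lambda^2\le\frac12$, and put $\sigma=\alpha(\gamma-1)/(\gamma+1)$. For a large $R_0$ independent of $T$, and $T=\lambda^{-i}R_0$, the iteration runs down to $R=R_0$, with $\eps_R+|a_R-a|=O(R^{-\sigma})$. Translate vertically so that $\zeta_{R_0}=0$. Then $\zeta_R=O(R^{2-\sigma})$, and \eqref{eq:ap2} gives
\begin{equation}\label{eq:asym}
F=aP+o(r^2+|z|)\qquad\text{as }r^2+|z|\to\infty
\end{equation}
on $\Sigma_T\cap Q_{T/8}(0)$, uniformly in $T$.

Over a fixed ball, \eqref{eq:asym} excludes all values of $|z|$ between a constant and $T^2/64$. Since $\Sigma_T$ meets $Q_{R_0}(0)$, the graphing functions are locally uniformly bounded. By the interior gradient estimate, they subconverge to an entire solution $u$. Its graph $\Sigma$ satisfies \eqref{eq:asym} and is trapped in $Q_R(0)$ for all large $R$. The function $u$ is even, and by \eqref{eq:asym} it tends to $-\infty$ along rays on which $F<0$. So $\Sigma$ is not convex.

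\smallskip
\noindent{\it Step 2: curvature bounds.}
Let $p_k=(x_k,z_k)\in\Sigma$ diverge, and put $r_k=|x_k|$ and $R^2=r_k^2+|z_k|$. By \eqref{eq:asym}, $r_k\ge c\rho$ for large $k$. The flows rescaled about $(0,z_k)$ by $1/r_k$ subconverge to the static cylinder over a level set of $F$. The multiplicity is one by \eqref{eq:lim}, so convergence is smooth for $r>0$. Hence $|A|(p_k)\le C/r_k$ for large $k$.

By \eqref{eq:asym}, \eqref{eq:vF} and \eqref{eq:der}, we have $\Phi_z\to a$ on $\{r=2R,\ |z-z_k|\le4R^2\}$. So $H\ge\frac a2r^{-\gamma}$ there. On $\Sigma\cap\{L'\rho\le r\le2R,\ |z-z_k|\le4R^2\}$ put
\[
\psi=r^{-\gamma}\Big(1+\frac{r^2}{R^2}-\frac{(z-z_k)^2}{2R^4}-6\Big(\frac{L'\rho}{r}\Big)^{1/2}\Big).
\]
Since $d\ge3$, \eqref{eq:Jcone} gives $J\psi>0$ for a large $L'=L'(n)$. We have $\psi\le5r^{-\gamma}$ on $\{r=2R\}$, and $\psi\le0$ on the rest of the boundary. The maximum principle for $\psi/H$ gives $H\ge a\psi/10$. In particular,
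\[
H\ge\frac a{40}\,r^{-\gamma}\qquad\text{for }144L'\rho\le r\le2R,\quad|z-z_k|\le R^2/2 .
\]
This applies to $p_k$ if $r_k\ge144L'\rho$. Otherwise $c\rho\le r_k\le C\rho$, and at scale $\rho$ the flows subconverge smoothly to $\{F=\pm1\}$. We then apply the Harnack inequality between $p_k$ and a point with $r=144L'\rho$ and $z=z_k+\rho^2$. In both cases $H(p_k)\ge c\,a\,r_k^{-\gamma}$.

Therefore $\limsup|A|^\gamma/H\le C(n)/a$ at infinity. Since $H$ can tend to zero only at infinity, taking $a$ large proves Theorem \ref{thm:ex}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AA} Allard, W.K., Almgren, F.J., {\em On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. (2) {\bf 113} (1981), 215--265.

\bibitem{CCMS} Chodosh, O., Choi, K., Mantoulidis, C., Schulze, F., {\em Mean curvature flow with generic initial data}, Invent. Math. {\bf 237} (2024); arXiv:2003.14344.

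\bibitem{CZ} Chow, T.-K.A., Zhu, J., {\em Convexity of entire graphical translators}, arXiv:2612.37086.

\bibitem{DPW} D\'avila, J., del Pino, M., Wei, J., {\em A Bernstein problem for translating solutions to the mean curvature flow}, arXiv:2609.04675.

\bibitem{ES} Edelen, N., Spolaor, L., {\em Regularity of minimal surfaces near quadratic cones}, Ann. of Math. (2) {\bf 198} (2023); arXiv:1910.00441.

\bibitem{HS} Hardt, R., Simon, L., {\em Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. {\bf 362} (1985), 102--129.

\bibitem{Hui} Huisken, G., {\em Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. {\bf 31} (1990), 285--299.

\bibitem{I94} Ilmanen, T., {\em Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. {\bf 108} (1994), no. 520.

\bibitem{I96} Ilmanen, T., {\em A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations {\bf 4} (1996), 443--467.

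\bibitem{LNZ} Lee, T.-K., Naff, K., Zhu, J., {\em Planarity and convexity for pinched ancient solutions of mean curvature flow}, arXiv:2504.17922.

\bibitem{Ser} Serrin, J., {\em The problem of Dirichlet for quasilinear elliptic differential equations with many independent variables}, Philos. Trans. Roy. Soc. London Ser. A {\bf 264} (1969), 413--496.

\bibitem{Sim} Simon, L., {\em A general asymptotic decay lemma for elliptic problems}, Handbook of Geometric Analysis, No. 1, International Press (2008), 381--411.

\bibitem{SW} Solomon, B., White, B., {\em A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. {\bf 38} (1989), 683--691.

\bibitem{SS} Spruck, J., Sun, L., {\em Convexity of 2-convex translating solitons to the mean curvature flow in $\R^{n+1}$}, J. Geom. Anal. {\bf 31} (2021), 4074--4091.

\bibitem{SX} Spruck, J., Xiao, L., {\em Complete translating solitons to the mean curvature flow in $\R^3$ with nonnegative mean curvature}, Amer. J. Math. {\bf 142} (2020), 993--1015.

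\bibitem{W97} White, B., {\em Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. {\bf 488} (1997), 1--35.

\bibitem{W00} White, B., {\em The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. {\bf 13} (2000), 665--695.

\bibitem{W05} White, B., {\em A local regularity theorem for mean curvature flow}, Ann. of Math. (2) {\bf 161} (2005), 1487--1519.

\bibitem{Wic} Wickramasekera, N., {\em A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. (2) {\bf 179} (2014), 843--1007.

\bibitem{XY} Xie, J., Yu, J., {\em Convexity of 2-convex translating and expanding solitons to the mean curvature flow in $\R^{n+1}$}, arXiv:2211.14281.

\bibitem{Zhao} Zhao, E., {\em Curvature estimates and convexity of entire graphical translating solitons}, arXiv:2612.50923.

\bibitem{Zhu} Zhu, J.J., {\em First stability eigenvalue of singular minimal hypersurfaces in spheres}, Calc. Var. Partial Differential Equations {\bf 57} (2018); arXiv:1610.04816.

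\end{thebibliography}
\end{document}
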